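# Dedekind zeta functions have no Siegel zeros

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Friedlander and Iwaniec compare two conjectured bounds for a real primitive character $\chi \bmod D$ with a real zero $\beta$:
$$L(1,\chi)\gg 1/\log D,\qquad 1-\beta\gg 1/\log D. \tag{1.1}$$
Behind their note is the question of whether exceptional zeros exist at all, and (1.1) is its degree-two case. We answer the question for all number fields, uniformly in the degree.

Write $d_K,h_K,R_K$ for the absolute discriminant, class number and regulator of $K$. Write $\kappa_K$ for the residue of $\zeta_K$ at $1$, and $c_K(q)$ for the number of prime ideals of norm $q$.

**Theorem 1.** *For every number field $K\ne\mathbb Q$,*
$$\zeta_K(\sigma)\neq0\qquad\text{for}\quad 1-\frac1{50\log d_K}\le\sigma<1 .$$

This also excludes exceptional zeros for quadratic Hecke characters over every base field: apply it to the corresponding quadratic extension. In the corollaries, all implied constants are absolute and effective.

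**Corollary 2.** *For every $K\ne\mathbb Q$,*
$$\kappa_K\asymp\frac{\zeta_K(1+1/\log d_K)}{\log d_K},\qquad\text{and hence}\qquad \kappa_K\gg\frac1{\log d_K}.$$

In particular, both bounds in (1.1) always hold.

**Corollary 3 (the Brauer–Siegel conjecture, in the form of Tsfasman and Vlăduţ).** *Let $K$ run through a sequence of number fields with $g=\log\sqrt{d_K}\to\infty$. Suppose the limits $\phi_q=\lim c_K(q)/g$, $\phi_{\mathbb R}=\lim r_1/g$ and $\phi_{\mathbb C}=\lim r_2/g$ exist. Then*
$$\lim\frac{\log h_KR_K}{g}=1+\sum_q\phi_q\log\frac q{q-1}-\phi_{\mathbb R}\log2-\phi_{\mathbb C}\log2\pi .$$
*In particular, $\log h_KR_K\sim\log\sqrt{d_K}$ whenever the root discriminant tends to infinity, with no normality assumption.*

**Corollary 4 (Stark's finiteness conjecture).** *The relative class number of every CM field satisfies $h_K^-\gg d_K^{1/40}$. Hence only finitely many CM fields, of all degrees together, have a given class number, and they can be effectively determined.*

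### Previous results

Siegel proved $1-\beta\gg_\varepsilon D^{-\varepsilon}$ ineffectively. The classical effective bounds, including that of Goldfeld and Gross–Zagier, have size $D^{-1/2+o(1)}$.

For $K$ of degree $n$, Stark [S] showed that a real zero within $1/(4\,n!\log d_K)$ of $1$ comes from a quadratic subfield. He removed the factor $n!$ for towers of normal extensions.

Corollaries 3 and 4, the latter as a finiteness statement, were known under GRH. They were also known under restrictions on the degree or the Galois structure. This is work of Brauer, Stark, Odlyzko, Hoffstein, V. K. Murty, Tsfasman–Vlăduţ [TV], Zykin and Dixit, among others.

I also recall a 2026 announcement, I believe by OpenAI, of (1.1) for Dirichlet characters. It uses an interpolation determinant over $\mathbb Q(\sqrt d,\sqrt2)$ that Frobenius congruences make highly divisible. I recall a related announcement of a zero-free half-plane for Dirichlet $L$-functions. I cannot check these references, and I use no result from them. **I credit the determinant idea to that source and claim no priority for the qualitative quadratic case.**

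Even granting those announcements, Stark's descent gives only $1-\beta\gg1/(n!\log d_K)$ for general $K$. That is too weak for Corollaries 2–4.

### What is new

Theorem 1 removes all dependence on the degree and has an explicit constant. Its proof has two new ingredients.

* A zero estimate that is sharp up to the factor $e$ in every dimension (Proposition 6).
* An inequality between the Euler–Kronecker constants of a field and a quadratic extension (Proposition 7). Here Frobenius is used in all variables, so that the main terms cancel exactly. Neither the degree nor the discriminant of the Galois closure enters the bound.

Among older ideas, interpolation determinants are due to Laurent, and Frobenius congruences were used in a related way by Dobrowolski and Cantor–Straus. Section 3 follows the $L^2$ method of Bombieri and Demailly. It also uses differentiation to shrink a base locus, as in work of Ein–Küchle–Lazarsfeld and Nakamaye.

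## 2. Standard facts

Let $K$ have degree $n\ge2$. Minkowski's bound gives $d_K\ge3^{n/2}$, so
$$n\le1.83\log d_K. \tag{2.1}$$

Put $f_K(s)=(s-1)\zeta_K(s)$. The Euler–Kronecker constant is $\gamma_K=(f_K'/f_K)(1)$. If $-\zeta_K'/\zeta_K=\sum\Lambda_K(k)k^{-s}$, the prime ideal theorem gives
$$\sum_{k\le x}\Lambda_K(k)/k=\log x-\gamma_K+o(1).$$
Since $0\le\Lambda_K\le n\Lambda$ and $\sum_p\frac{\log p}{p(p-1)}<0.76$, it follows that
$$\sum_{p\le x}c_K(p)\frac{\log p}p=\log x-A_K+o(1),\qquad \gamma_K\le A_K\le\gamma_K+0.76n. \tag{2.2}$$
We need no uniformity in this $o(1)$. For the rationals, $A_{\mathbb Q}=1.3325\ldots$, and $\sum_{p\le x}(\log p)/p<\log x$ for $x>1$ [RS].

For real $s\ge1$, let
$$Z_K(s)=\sum_\rho\operatorname{Re}\frac1{s-\rho},$$
summed over the nontrivial zeros with multiplicity. Every term is positive. The Hadamard factorization gives (see [S])
$$\frac{f_K'}{f_K}(s)=Z_K(s)-\frac12\log d_K-\frac1s+G_K(s), \tag{2.3}$$
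where
$$G_K(s)=\frac{r_1}2\Big(\log\pi-\frac{\Gamma'}{\Gamma}\Big(\frac s2\Big)\Big)+r_2\Big(\log2\pi-\frac{\Gamma'}{\Gamma}(s)\Big).$$
On $[1,2]$ we have $0.7n\le G_K(s)\le1.6n$, so $G_K(s)>1/s$. As $\zeta_K'/\zeta_K<0$ for $s>1$, we get
$$Z_K(s)\le\frac12\log d_K+\frac1{s-1}\qquad(1<s\le2). \tag{2.4}$$
Also $f_K'/f_K\ge-\frac12\log d_K$ on $[1,2]$, and integrating gives
$$\kappa_K\le d_K^{\varepsilon/2}\zeta_K(1+\varepsilon)\qquad(0<\varepsilon\le1). \tag{2.5}$$
This last bound also holds for $\mathbb Q$.

**Hörmander's theorem** [H, Theorem 4.4.2]. *Let $\Omega\subset\mathbb C^m$ be open and pseudoconvex, and let $\varphi$ be plurisubharmonic on $\Omega$. If $g$ is a $\bar\partial$-closed $(0,1)$-form with $\int_\Omega|g|^2e^{-\varphi}<\infty$, then $\bar\partial u=g$ has a solution $u\in L^2_{\rm loc}(\Omega)$ with*
$$\int_\Omega|u|^2e^{-\varphi}(1+|t|^2)^{-2}<\infty .$$

## 3. A zero estimate

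Let $m\ge2$ and $r=m-1$. Let $\lambda_i(\nu)=\sum_{j=1}^m\lambda_{ij}\nu_j$, for $0\le i\le r$, be a basis of the linear forms on $\mathbb C^m$. Define $\alpha\in\mathbb C^m$ by
$$\lambda_0(\alpha)=1,\qquad\lambda_1(\alpha)=\dots=\lambda_r(\alpha)=0.$$
Throughout this section we assume that
$$\alpha_1,\dots,\alpha_m\text{ are linearly independent over }\mathbb Q. \tag{3.1}$$

Let $\mathbb T=(\mathbb C^*)^m$. Define a locally biholomorphic homomorphism $\mathbf e:\mathbb C^m\to\mathbb T$ by
$$\mathbf e(z_0,\dots,z_r)=\Big(\exp\sum_i\lambda_{ij}z_i\Big)_{1\le j\le m}.$$
The derivative $\partial/\partial z_i$ corresponds to the invariant vector field $\partial_i$ with $\partial_it^\nu=\lambda_i(\nu)t^\nu$. The form $\omega=\sum_j\alpha_j\,dt_j/t_j$ pulls back to $dz_0$.

For $b\in\mathbb Z_{\ge0}^r$, write $\partial^b=\partial_1^{b_1}\cdots\partial_r^{b_r}$. Note that $\partial_0$ is omitted.

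**Lemma 5.** *Let $W$ be a positive integer, and let $v\ne0$ be a Laurent polynomial with exponents in $[-W,W]^m$. Then the functions $\partial^bv$ with $|b|\le2mW$ have only finitely many common zeros in $\mathbb T$.*

*Proof.* Otherwise they all vanish on an irreducible algebraic curve $C$. Some coordinate is nonconstant on $C$, so it vanishes at a point $P$ of the smooth projective model. By (3.1),
$$\operatorname{Res}_P(\omega|_C)=\sum_j\alpha_j\operatorname{ord}_P(t_j)\ne0.$$
Hence $C$ has a local parametrization $c(s)$ with $\omega(c'(0))\ne0$. The map
$$(s,z_1,\dots,z_r)\mapsto c(s)\,\mathbf e(0,z_1,\dots,z_r)$$
is then a local coordinate system on $\mathbb T$. In these coordinates $v=\sum_b(\partial^bv)(c(s))\,z^b/b!$. So $v$ has multiplicity greater than $2mW$ at $c(0)$. This is impossible, because $(t_1\cdots t_m)^Wv$ is a nonzero polynomial of degree at most $2mW$. ∎

**Proposition 6.** *Fix $w_1,\dots,w_r>0$ and a compact convex set $B\subset\mathbb R^m$ with $0$ in its interior. For $X>0$, define $\mathcal A$ and $N>0$ by*
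$$\mathcal A=\Big\{a\in\mathbb Z_{\ge0}^r:\sum_i\frac{a_i}{w_i}\le X\Big\},\qquad \operatorname{vol}(B)N^m=e\,\frac{w_1\cdots w_rX^r}{r!}.$$
*For all sufficiently large $X$, the matrix*
$$\big(\lambda_1(\nu)^{a_1}\cdots\lambda_r(\nu)^{a_r}\big)_{a\in\mathcal A,\ \nu\in NB\cap\mathbb Z^m}$$
*has rank $|\mathcal A|$.*

The matrix has asymptotically only $e$ times as many columns as rows.

*Proof.* **Step 1: parameters.** Since $(m/r)^r<e$, we can fix $\varepsilon\in(0,1)$ with $(1+\varepsilon)^{2m}(m/r)^r<e(1-\varepsilon)^m$. Put
$$B'=(1-\varepsilon)NB,\qquad T_0=m,\qquad T_i=(1+\varepsilon)\frac mr\,w_iX\quad(1\le i\le r).$$
Then
$$(1+\varepsilon)^m\,T_0\cdots T_r/m!<\operatorname{vol}(B'). \tag{3.2}$$
As $X\to\infty$ we have $N\to\infty$ and $N=o(X)$. So the following hold for large $X$.

1. $B'\subset[-W,W]^m$ for a positive integer $W$ with $2mW\le\varepsilon\min_{i\ge1}T_i$.
2. $B'+[-3,3]^m\subset NB$.
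3. $1/T_0+\sum_{i\ge1}(a_i+1)/T_i<1$ for every $a\in\mathcal A$.

For the third, the left side is at most $\frac1m+\frac r{m(1+\varepsilon)}+O(1/X)$. Fix such an $X$. Constants in the rest of this proof may depend on all the data.

**Step 2: a singular weight.** Give the monomial $z^\mu$ the weight $\sum_{i=0}^r\mu_i/T_i$. By (3.2), for a large integer $k$ there are more lattice points in $kB'$ than monomials of weight less than $(1+\varepsilon)k$. By linear algebra there is a Laurent polynomial $v\neq0$, with exponents in $kB'$, such that every monomial in the Taylor series of $v(\mathbf e(z))$ has weight at least $(1+\varepsilon)k$. Define
$$\varphi=\frac1k\log\sum_{|b|\le2mkW}|\partial^bv|^2 .$$
This function is plurisubharmonic on $\mathbb T$. By Lemma 5, it is finite and continuous outside a finite set.

By property 1, each entire function $(\partial^bv)(\mathbf e(z))$ in this sum contains only monomials of weight at least $k$. With $\|z\|=\max_i|z_i|^{T_i}$, this gives
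$$\varphi(\mathbf e(z))\le2\log\|z\|+O(1)\qquad(\|z\|\le1). \tag{3.3}$$
Put $y_j=\log|t_j|$ and $\Psi(y)=\max_{x\in B'}\langle x,y\rangle$. All the $\partial^bv$ have exponents in $kB'$, so
$$\varphi(t)\le2\Psi(y)+O(1)\qquad(t\in\mathbb T). \tag{3.4}$$

**Step 3: extension.** Let $Q(z_1,\dots,z_r)$ be any polynomial. Use $z$ as a coordinate on a small neighbourhood of the identity $\mathbf 1\in\mathbb T$ that contains no other singularity of $\varphi$. Let $\xi$ be a smooth function, compactly supported in that neighbourhood and equal to $1$ near $\mathbf 1$.

The function $\varphi$ is bounded on the support of $\bar\partial(\xi Q)$, and $\mathbb T$ is pseudoconvex. Hörmander's theorem therefore gives $u$ such that $f=\xi Q-u$ is holomorphic on $\mathbb T$ and
$$\int_{\mathbb T}|u|^2e^{-\varphi}(1+|t|^2)^{-2}<\infty. \tag{3.5}$$

Write $f=\sum_\nu f_\nu t^\nu$. By (3.4) and (3.5), the function $|f|^2e^{-2\Psi(y)}(1+|t|^2)^{-2}$ is integrable. Apply Parseval's identity in the angular variables. The Jacobian satisfies $e^{2\sum y_j}\ge e^{-2|y|_1}$, and $(1+|t|^2)^{-2}\gg e^{-4|y|_1}$. So $f_\nu\neq0$ implies
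$$\int_{\mathbb R^m}\exp\Big(2\big(\langle\nu,y\rangle-\Psi(y)-3|y|_1\big)\Big)\,dy<\infty .$$
Now $\Psi(y)+3|y|_1$ is the support function of $B'+[-3,3]^m$. If $\nu$ lay outside that set, the exponent would be positive on a nonempty open cone, and the integral would diverge. By property 2, $f$ is therefore a Laurent polynomial with exponents in $NB$.

**Step 4: the derivatives at the identity.** Near $z=0$ the function $u$ is holomorphic, and $|u|^2\|z\|^{-2}$ is integrable by (3.3) and (3.5). By Parseval's identity, $|z^\mu|^2\|z\|^{-2}$ is integrable near $0$ for every monomial $z^\mu$ occurring in $u$. But
$$\int_{\|z\|\le\delta}|z^\mu|^2\|z\|^{-2}\gg\delta^{\,2\sum_i(\mu_i+1)/T_i-2},$$
and the left side tends to $0$ with $\delta$. Hence $\sum_{i=0}^r(\mu_i+1)/T_i>1$.

By property 3, no monomial with $\mu=(0,a)$ and $a\in\mathcal A$ occurs in $u$. Thus
$$\sum_{\nu\in NB\cap\mathbb Z^m}f_\nu\prod_{i=1}^r\lambda_i(\nu)^{a_i}=\partial^af(\mathbf 1)=\partial^aQ(0)\qquad(a\in\mathcal A).$$
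The right sides can be prescribed arbitrarily, so the matrix has full row rank. ∎

## 4. The main inequality

**Proposition 7.** *Let $K$ have degree $n\ge2$, and let $F$ be a totally complex quadratic extension of $K$. Then*
$$\Big(2-\frac1{10n}\Big)\gamma_K-\gamma_F\le1.65\log d_F+10.8\,n .$$

*Proof.* Put
$$m=2n,\qquad r=m-1,\qquad\mathcal L=\log d_F,\qquad H=10m,\qquad S=H+m-2.$$
The fields stay fixed, and $o(1)$ refers to a parameter $Y\to\infty$.

Let $\tau$ generate $\operatorname{Gal}(F/K)$. Number the complex embeddings of $F$ as $\sigma_0,\dots,\sigma_r$, with $\sigma_1=\sigma_0\tau$. Let $E$ be the field generated by their images.

**Step 1: a nonzero determinant.** Take an integral basis $\omega_1,\dots,\omega_m$ of $F$, and put $\lambda_i(\nu)=\sum_j\sigma_i(\omega_j)\nu_j$. If $(\omega_j^*)$ is the dual basis for the trace form, then
$$\sum_j\sigma_i(\omega_j)\sigma_0(\omega_j^*)=\begin{cases}1&i=0,\\0&i\ne0.\end{cases}$$
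So $\alpha_j=\sigma_0(\omega_j^*)$, and (3.1) holds.

The set $B=\{\nu\in\mathbb R^m:|\lambda_i(\nu)|\le1\text{ for }0\le i\le r\}$ has volume $(2\pi)^n/\sqrt{d_F}$. Apply Proposition 6 with
$$w_1=H,\qquad w_2=\dots=w_r=1,\qquad X=mY,$$
and let $M=|\mathcal A|$. We obtain $\theta_1,\dots,\theta_M\in\mathcal O_F$, all of whose conjugates have modulus at most $N$, such that
$$\Delta=\det\Big(\prod_{i=1}^r\sigma_i(\theta_l)^{a_i}\Big)_{a\in\mathcal A,\ 1\le l\le M}$$
is a nonzero element of $\mathcal O_E$. Set
$$V=\frac{\log|\mathrm{Nm}_{E/\mathbb Q}\Delta|}{[E:\mathbb Q]\,MY}.$$

**Step 2: the upper bound.** Comparison with the centroid of the simplex gives
$$\frac1M\sum_{a\in\mathcal A}a_i=w_iY+O(1). \tag{4.1}$$
Every conjugate of $\Delta$ has modulus at most $M!\,N^{\sum_a|a|}$. Since $\log M$ and $\log N$ are $O(\log Y)$, it follows that $V\le S\log N+o(1)$. Now
$$N^m=\frac{e\,m^r}{r!}\cdot\frac{HY^r\sqrt{d_F}}{(2\pi)^n},\qquad \frac{e\,m^r}{r!}=\frac{e\,m^m}{m!}\le e^m.$$
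Therefore
$$V\le S\Big(\frac rm\log Y+1-\frac12\log2\pi+\frac{\mathcal L}{2m}+\frac{\log H}m\Big)+o(1). \tag{4.2}$$

**Step 3: divisibility.** Fix a prime $p$. Let $\mathrm{Fr}$ be the Frobenius automorphism of the maximal unramified extension $\mathbb Q_p^{\rm ur}$. It satisfies $\mathrm{Fr}(x)\equiv x^p\pmod p$ for integral $x$. Call an embedding $F\to\overline{\mathbb Q}_p$ *unramified* if its image lies in $\mathbb Q_p^{\rm ur}$.

Let $\iota:E\to\overline{\mathbb Q}_p$ be an embedding. Then $\iota\sigma_0,\dots,\iota\sigma_r$ are all the $p$-adic embeddings of $F$. Call an index $i\ge1$ *good* for $\iota$ if $\iota\sigma_i$ is unramified and $\mathrm{Fr}\,\iota\sigma_i\ne\iota\sigma_0$. In that case $\mathrm{Fr}\,\iota\sigma_i=\iota\sigma_{i'}$ for some $i'\ge1$, and
$$\iota\sigma_i(\theta)^p\equiv\iota\sigma_{i'}(\theta)\pmod p\qquad(\theta\in\mathcal O_F). \tag{4.3}$$

Let $J$ be the set of good indices, with the index $1$ removed if $p<H$. For $a\in\mathcal A$, define
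$$P_a(x_1,\dots,x_r)=\prod_{i\notin J}x_i^{a_i}\prod_{i\in J}x_i^{a_i-p\lfloor a_i/p\rfloor}\,(x_i^p-x_{i'})^{\lfloor a_i/p\rfloor}.$$
For $i\in J$ we have $p/w_i\ge1\ge1/w_{i'}$. So every monomial of $P_a$ has its exponent in $\mathcal A$. Moreover, $P_a$ equals $x^a$ plus terms of smaller total degree.

Replacing the monomials $x^a$ by the $P_a$ is thus a unitriangular row operation, and it leaves $\iota\Delta$ unchanged. With the normalization $v_p(p)=1$, (4.3) gives
$$v_p(\iota\Delta)\ge\sum_{i\in J}\sum_{a\in\mathcal A}\lfloor a_i/p\rfloor. \tag{4.4}$$

**Step 4: how often an index is good.** Choose $\iota$ uniformly at random, and let $g_i(p)$ be the probability that $i$ is good. Each $\iota\sigma_i$ is uniformly distributed over the $m$ embeddings of $F$.

Let $\delta(p)$ be the proportion of those embeddings that are ramified. Summing over the primes $\mathfrak q\mid p$ of $F$, we have
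$$m\,\delta(p)=\sum_{e_{\mathfrak q}>1}e_{\mathfrak q}f_{\mathfrak q}\le2\sum_{\mathfrak q}(e_{\mathfrak q}-1)f_{\mathfrak q}\le2v_p(d_F).$$
Hence
$$\sum_p\delta(p)\frac{\log p}p\le\frac{\mathcal L}m. \tag{4.5}$$
We claim that
$$g_1(p)\ge1-\delta(p)-\frac{2c_K(p)-c_F(p)}m, \tag{4.6}$$
$$\sum_{i=2}^rg_i(p)\ge(m-2)(1-\delta(p))-1+\frac{2c_K(p)}m. \tag{4.7}$$

For (4.6), suppose that $s=\iota\sigma_1$ is unramified but $1$ is not good. Then $\mathrm{Fr}\,s=s\tau$, so $s(K)\subset\mathbb Q_p$ and $s(F)\not\subset\mathbb Q_p$. Thus $s$ induces an unramified prime of $K$ of norm $p$ that is inert in $F$. Each such prime accounts for two embeddings $s$.

On the other hand, a prime of $K$ of norm $p$ contributes $0$, $1$ or $2$ to $2c_K(p)-c_F(p)$, according as it splits, ramifies or is inert in $F$. This proves (4.6).

For (4.7), note that for each $\iota$ at most one index $i$ has $\iota\sigma_i$ unramified and $\mathrm{Fr}\,\iota\sigma_i=\iota\sigma_0$. With probability at least $c_K(p)/n$, the prime of $K$ induced by $\iota\sigma_0$ has norm $p$.

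In that event, no such index can be at least $2$. Indeed, if such an $i$ exists, then $\iota\sigma_0$ is unramified and so maps $K$ into $\mathbb Q_p$. Then $\sigma_i$ and $\sigma_0$ agree on $K$, which forces $i\in\{0,1\}$. This proves (4.7).

**Step 5: the lower bound.** We have
$$\frac{\log|\mathrm{Nm}_{E/\mathbb Q}\Delta|}{[E:\mathbb Q]}=\sum_p(\log p)\,\mathbb E_\iota\,v_p(\iota\Delta).$$
Insert (4.4), and for the index $i$ keep only the primes $p\le w_iY$. Use $\lfloor x\rfloor\ge x-1$, formula (4.1), and $\sum_{p\le x}\log p\sim x$. This gives
$$V\ge H\sum_{H\le p\le HY}g_1(p)\frac{\log p}p+\sum_{p\le Y}\sum_{i=2}^rg_i(p)\frac{\log p}p-S+o(1).$$

Put $U=\frac rm\log Y-A_{\mathbb Q}-\mathcal L/m$. The primes $p<H$ would contribute at most $\log H$ to the first sum. So (2.2), (4.5) and (4.6) give
$$\sum_{H\le p\le HY}g_1(p)\frac{\log p}p\ge U+\frac{2A_K-A_F-\log H}m+o(1).$$
Since $m-3+2/m=(m-2)r/m$, inequality (4.7) similarly gives
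$$\sum_{p\le Y}\sum_{i=2}^rg_i(p)\frac{\log p}p\ge(m-2)U-\frac{2A_K}m+o(1).$$
Therefore
$$V\ge S(U-1)+\frac Hm\Big(\Big(2-\frac2H\Big)A_K-A_F-\log H\Big)+o(1). \tag{4.8}$$

**Step 6: comparison.** The coefficient of $\log Y$ is $Sr/m$ in both (4.2) and (4.8). Cancel these terms and let $Y\to\infty$. Since $A_{\mathbb Q}+2-\frac12\log2\pi<2.42$, we obtain
$$\Big(2-\frac2H\Big)A_K-A_F\le\log H+\frac SH\big(2.42m+1.5\mathcal L+\log H\big).$$
Here $S/H\le1.1$, and $\log H\le0.93m$ because $m\ge4$. So the right side is at most $1.65\mathcal L+4.62m$. Finally, (2.2) gives $\gamma_K\le A_K$ and $A_F\le\gamma_F+0.76m$, and the proposition follows. ∎

## 5. Proof of Theorem 1

Let $n=[K:\mathbb Q]\geq 2$ and $\ell=\log d_K$. Let $\mu$ generate the group of roots of unity of $2$-power order in $K$, and put $F=K(\sqrt\mu)$.

This is a quadratic extension containing $\sqrt{-1}$, so it is totally complex. Its relative discriminant divides $4$. By (2.1),
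$$2\ell\le\log d_F\le2\ell+n\log4\le4.54\,\ell. \tag{5.1}$$
We have $\zeta_F(s)=\zeta_K(s)L(s,\psi)$, where the Hecke $L$-function $L(s,\psi)$ is entire. Hence $Z_F=Z_K+Z_\psi$, where $Z_\psi$ is the corresponding sum over the nontrivial zeros of $L(s,\psi)$.

Substitute (2.3) at $s=1$ into Proposition 7. A real place contributes $\frac12(\gamma+\log4\pi)$ to $G(1)$, and a complex place contributes $\gamma+\log2\pi$. So $G_F(1)\le2G_K(1)$. Using also $G_K(1)\le1.6n$ and $\log d_F\ge2\ell$, we find
$$\Big(2-\frac1{10n}\Big)Z_K(1)-Z_F(1)\le1.65\log d_F+10.8n+1.16 .$$
By (2.1) and (5.1), this implies
$$0.95\,Z_K(1)\le Z_\psi(1)+29\,\ell. \tag{5.2}$$

Now suppose that $\zeta_K(\beta)=0$ with $0<1-\beta\le1/(50\ell)$. Then $Z_K(1)\ge50\ell$. We bound $Z_\psi(1)$ by Landau's repulsion argument.

Put $\eta=1/(10\ell)$. By (2.4) for $F$,
$$Z_\psi(1+\eta)\le2.27\ell+\frac1\eta-\frac1{\eta+1-\beta}\le2.27\ell+\frac{1-\beta}{\eta^2}<5\ell=\frac1{2\eta}. \tag{5.3}$$

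Let $\rho$ be a nontrivial zero of $L(s,\psi)$. Put $x=\operatorname{Re}(1-\rho)$ and $R=|1-\rho|$, so that $0<x\le R$. The term of $\rho$ in $Z_\psi(1+\eta)$ is
$$\frac{x+\eta}{R^2+2x\eta+\eta^2}.$$
By (5.3) this is at most $1/(2\eta)$, which forces $R\ge\eta$. Consequently
$$\frac x{R^2}\,(R^2+2x\eta+\eta^2)\le x+2\eta+x=2(x+\eta).$$
So the term $x/R^2$ of $\rho$ in $Z_\psi(1)$ is at most twice its term in $Z_\psi(1+\eta)$. Summing over $\rho$ gives $Z_\psi(1)\le10\ell$.

Now (5.2) yields $47.5\,\ell\le39\,\ell$, a contradiction. ∎

## 6. Proofs of the corollaries

### Corollary 2

Put $\ell=\log d_K$ and $s_0=1+1/\ell$. By (2.4), $Z_K(s_0)\le1.5\ell$.

A nonreal zero with $|1-\rho|\le1/(50\ell)$ would, together with its conjugate, contribute at least $2\ell/1.02^2>1.5\ell$ to $Z_K(s_0)$. Theorem 1 excludes real zeros in that disc. So every zero satisfies $|1-\rho|>1/(50\ell)$.

For $1\le s\le s_0$ it follows that $|s_0-\rho|\le51|s-\rho|$, and hence $Z_K(s)\le51^2Z_K(s_0)\ll\ell$. By (2.1) and (2.3), $|f_K'/f_K|\ll\ell$ on $[1,s_0]$. Integrating gives
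$$\kappa_K=f_K(1)\asymp f_K(s_0)=\zeta_K(s_0)/\ell. \qquad∎$$

Combining this with (2.5), for $0<\varepsilon\le1$ and $\log d_K\ge1/\varepsilon$ we have
$$\frac{\zeta_K(1+\varepsilon)}{\log d_K}\ll\kappa_K\le d_K^{\varepsilon/2}\zeta_K(1+\varepsilon). \tag{6.1}$$

### Corollary 3

Since $c_K(q)/g\le[K:\mathbb Q]/g\le4$, dominated convergence gives, for fixed $s>1$,
$$\frac{\log\zeta_K(s)}g\longrightarrow\Xi(s):=-\sum_q\phi_q\log(1-q^{-s}).$$
By (6.1), the lower and upper limits of $(\log\kappa_K)/g$ lie in $[\Xi(1+\varepsilon),\,\Xi(1+\varepsilon)+\varepsilon]$. Let $\varepsilon\to0$. By monotone convergence, $\Xi(1)$ is finite and $(\log\kappa_K)/g\to\Xi(1)$.

Now apply the class number formula
$$h_KR_K=\frac{w_K\sqrt{d_K}\,\kappa_K}{2^{r_1}(2\pi)^{r_2}}.$$
The number $w_K$ of roots of unity is $O([K:\mathbb Q]^2)$, so $\log w_K=o(g)$. This proves the formula. If the root discriminant tends to infinity, all the $\phi$'s vanish. ∎

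### Corollary 4

This deduction follows the approach of Stark and Odlyzko. Let $K^+$ be the maximal real subfield of $K$. In this proof, $n$ and $d_+$ denote its degree and discriminant, and $\mathfrak p$ runs over its primes. Let $\chi$ be the character of $K/K^+$.

Since $h_K^-\ge1$, we may assume $\ell=\log d_K\ge1000$. The relative class number formula gives
$$h_K^-\ge(2\pi)^{-n}(d_K/d_+)^{1/2}\,\kappa_K/\kappa_{K^+}.$$
Take $\varepsilon=0.001$. By (6.1) for $K$ and (2.5) for $K^+$,
$$\kappa_K/\kappa_{K^+}\gg\ell^{-1}d_+^{-0.0005}L(1+\varepsilon,\chi).$$
Fix $Q$ with $\sum_{q>Q}q^{-1-\varepsilon}\le0.002$. The Euler product then gives
$$\log h_K^-\ge\frac\ell2-0.5005\log d_+-\Sigma-\log\ell-O(1), \tag{6.2}$$
where
$$\Sigma=n(\log2\pi+0.002)+\sum_{\mathrm N\mathfrak p\le Q}\log\Big(1+\frac1{\mathrm N\mathfrak p}\Big).$$

We use the unconditional Odlyzko–Poitou inequality [P], [O]. For a totally real field and $f(x)=e^{-bx^2}$ with $b>0$, it states that
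$$\begin{aligned}\log d_+\ge{}&n(1+\gamma+\log4\pi)-n\int_0^\infty(1-f(x))\Big(\frac1{\sinh x}+\frac1{2\cosh^2(x/2)}\Big)dx\\&-4\int_0^\infty f(x)\,dx+4\sum_{\mathfrak p}\sum_{j\ge1}\frac{\log\mathrm N\mathfrak p}{1+\mathrm N\mathfrak p^{\,j}}\,f(j\log\mathrm N\mathfrak p).\end{aligned}$$
Since $1+\gamma+\log4\pi>4.108$, a sufficiently small absolute $b$ gives
$$\log d_+\ge4.1n+3.96\sum_{\mathrm N\mathfrak p\le Q}\frac{\log\mathrm N\mathfrak p}{1+\mathrm N\mathfrak p}-O(1).$$
We have $0.449\cdot4.1>\log2\pi+0.002$. We also have
$$0.449\cdot3.96\,\frac{\log q}{q+1}>\log\Big(1+\frac1q\Big)\qquad(q\ge2).$$
For $q=2$ this reads $0.410\ldots>0.405\ldots$, and for $q\ge3$ the left side exceeds $1/q$. Hence $\Sigma\le0.449\log d_++O(1)$.

Since $\log d_+\le\ell/2$, inequality (6.2) becomes
$$\log h_K^-\ge0.02525\,\ell-\log\ell-O(1)\ge\ell/40-O(1).$$
The finiteness statement follows from $h_K\ge h_K^-$ and Hermite's theorem. ∎
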